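\documentclass[onecolumn,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{construction}{Construction}
\renewcommand{\theconstruction}{\Alph{construction}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title{Optimal Redundancy over Fixed Alphabets: Locally Repairable Codes and Double-Error-Correcting Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider long codes with all-symbol $(r,\delta)$-locality over a fixed alphabet of size $q$ that admits an MDS local code. For every distance $2\delta<d\le5\delta$, we show that the least possible redundancy is $\frac{\delta-1}{r+\delta-1}n+(\lfloor\frac{d-1}{2\delta}\rfloor+o(1))\log_q n$. The main step settles a classical problem on codes without locality: over every alphabet there are double-error-correcting codes of redundancy $(2+o(1))\log_q n$, which matches the Hamming bound. For $q\ge5$ the previous coefficient was $7/3$. Our codes are nonlinear, and we prove that for $r\ge2$ and $3\delta<d\le4\delta$ no linear code reaches the optimum. The method also gives linear codes of length $q^{3/2-o(1)}$ and distance $9$ or $10$ that meet the Singleton-type bound.
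\end{abstract}

\section{Introduction}

\IEEEPARstart{A}{distributed} storage system spreads encoded data over many nodes. Its code has to survive the occasional loss of several nodes at once, and it has to repair the far more frequent small failures cheaply. The first requirement concerns the minimum distance $d$. The second led to \emph{locally repairable codes} (LRCs) \cite{GHSY}. In the form introduced by Prakash \emph{et al.} \cite{PKLK}, every symbol belongs to a repair set of at most $r+\delta-1$ symbols, within which any $\delta-1$ erasures can be corrected. This property is called $(r,\delta)_a$-locality. An $[n,k,d]_q$ code that has it obeys the Singleton-type bound
\begin{equation}\label{eq:singleton}
d\le n-k+1-\left(\left\lceil\frac kr\right\rceil-1\right)(\delta-1).
\end{equation}

Much is known about the best distance when the field may grow with the length. Tamo and Barg \cite{TB} attained \eqref{eq:singleton} over fields of size $O(n)$. Song \emph{et al.} \cite{SDYL}, Westerb\"ack \emph{et al.} \cite{WFEH} and Khabbazian \cite{Kh} examined the parameters for which equality is possible. Cai \emph{et al.} \cite{CFMST} studied how repair sets can overlap, and found the exact optimum in several ranges where \eqref{eq:singleton} is out of reach.

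Storage systems, however, usually work with a fixed alphabet, such as bits or bytes. For $d>2\delta$, and under mild conditions, the length of a linear code meeting \eqref{eq:singleton} is bounded in terms of $q$ \cite{GXY,CMST}. Long codes over a fixed alphabet therefore need further redundancy, and the question is how much. Alphabet-dependent bounds have been obtained by shortening \cite{CM}, by sphere packing \cite{WZL,Roth} and by linear programming \cite{LWX,KX}. Matching constructions are scarce once $d>3\delta$. One example is the family of binary codes with $r=\delta=2$ and $d=10$ in \cite{GC}.

The same difficulty is present without locality. By the Hamming bound, a $q$-ary code of length $n$ and distance $5$ has redundancy at least $2\log_q n-O(1)$. The coefficient $2$ is attained by BCH codes for $q=2,3$, and it is also attained for $q=4$ \cite{DZ}. For $q\ge5$, BCH codes give $3$, and the best coefficient known to us is Dumer's $7/3$ \cite{Du}. For general $d$ and $q\ge d-1$, Yekhanin and Dumer \cite{YD} obtained $d-3+\frac1{d-2}$. The value $3$ was already known for $d=6$ (see \cite{YD}).

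In this paper we construct, for every $q\ge2$ and $d\ge4$, codes of redundancy
\[
(d-3)\log_q n+O(\sqrt{\log n})
\]
(Theorem~\ref{thm:codes}). In particular, the Hamming bound gives the right coefficient for double-error-correcting codes over every alphabet. We also prove a sphere-packing bound for LRCs that allows nonlinear codes and overlapping repair sets. Together, these results determine the optimal redundancy of LRCs, up to $O(\sqrt{\log n})$, for all $2\delta<d\le5\delta$ and all alphabets that admit an MDS local code (Theorem~\ref{thm:main}). For $\delta=2$ this covers every alphabet, every locality, and the distances $5\le d\le10$. In part of the range, we show that the best LRCs are larger than all linear LRCs by a power of $n$. Table~\ref{tab} compares the old and new coefficients.

\begin{table}[t]
\centering
\caption{The coefficient of $\log_q n$ in the redundancy. The earlier values for LRCs come from concatenation and hold for all localities. Smaller values are known for particular parameters.}
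\label{tab}
\begin{tabular}{l|c|c|c}
Codes & Lower bound & Earlier constructions & This paper\\ \hline
No locality, $d=5$, $q\ge5$ & $2$ & $7/3$ \cite{Du} & $\mathbf 2$\\
No locality, $d\ge7$, $q\ge d-1$ & $\lfloor (d-1)/2\rfloor$ & $d-3+1/(d-2)$ \cite{YD} & $d-3$\\
LRCs, $3\delta<d\le4\delta$ & $1$ & $3/2$ (caps, see \cite{YD}) & $\mathbf 1$\\
LRCs, $4\delta<d\le5\delta$ & $2$ & $7/3$ (from \cite{Du}) & $\mathbf 2$
\end{tabular}
\end{table}

The construction draws on several earlier ideas. Its checks are power sums modulo a prime, as in Varshamov's codes \cite{Va}. Like Yekhanin and Dumer \cite{YD}, we exploit the restricted form of the supports of low-weight words. We exclude these supports with Behrend's sphere construction \cite{Be}, and the use of spheres against non-spherical patterns also appears in Euclidean Ramsey theory \cite{EGMRSS}. The closest precedent is Ruzsa's treatment of a single linear equation in four variables by means of a parabola \cite{Ru}. Haymaker, Tait and Timmons \cite{HTT} identified an obstacle to applying that technique to many equations simultaneously. Our new step is to lift every offending support from the prime field to the complex plane. Only finitely many patterns arise there, and none of them lies on a circle. A sphere construction over a ring of algebraic integers then removes each one.

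Section~\ref{sec:pre} fixes notation. Section~\ref{sec:rs} describes the repair sets of a code of nearly maximal size, and Section~\ref{sec:bounds} derives the bounds. Section~\ref{sec:loc} constructs the sets of locators, from which Section~\ref{sec:con} builds the codes. Section~\ref{sec:end} lists the cases that remain open.

\section{Preliminaries}\label{sec:pre}

Let $\Sigma$ be an alphabet of size $q\ge2$, not necessarily a prime power, and let $[n]=\{1,\dots,n\}$. A code is a nonempty set $\cC\subseteq\Sigma^n$, and its \emph{redundancy} is $n-\log_q|\cC|$. It has \emph{distance at least $d$} if distinct codewords differ in at least $d$ coordinates. For $S\subseteq[n]$, we write $\cC_S$ for the set of restrictions of codewords to $S$. Logarithms without a base are natural. Implied constants may depend on the fixed parameters of a statement, but not on the length or on the prime $p$ used below.

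\begin{definition}[\cite{PKLK}]
Let $r\ge1$, $\delta\ge2$ and $N=r+\delta-1$. A set $S\subseteq[n]$ is a \emph{repair set} of $\cC$ if $|S|\le N$ and $\cC_S$ has distance at least $\delta$. The code is an \emph{LRC with $(r,\delta)_a$-locality} if its repair sets cover $[n]$. Its \emph{excess} is
\[
\Delta(\cC)=\frac{rn}{N}-\log_q|\cC|.
\]
\end{definition}

Thus the redundancy of an LRC is $\frac{\delta-1}{N}n+\Delta(\cC)$. We denote by $\Delta_q(n,d;r,\delta)$ the least excess of such a code of length $n$ and distance at least $d$.

An \emph{MDS local code} is a subset of $\Sigma^N$ of size $q^r$ and distance at least $\delta$. Its projection to any $r$ coordinates is injective, and hence bijective. One exists for every $q$ if $\delta=2$ (take the words with sum zero modulo $q$), and for every prime power $q\ge N-1$ in general.

The bound for linear codes uses the following form of the cap-set theorem of Ellenberg and Gijswijt \cite{EG}. For a prime $\ell$, let
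\[
\gamma_\ell=\log_\ell\ \min_{0<x<1}\frac{1+x+\dots+x^{\ell-1}}{x^{(\ell-1)/3}}.
\]
Then $\gamma_\ell<1$, and $1/\gamma_2>1.088$.

\begin{lemma}[\cite{BCC}]\label{lem:tri}
Let $G$ be a finite vector space over $\F_\ell$, and let $a_i,b_i,c_i\in G$ for $i\in[f]$. If $a_i+b_j+c_k=0$ holds exactly when $i=j=k$, then $f\le3|G|^{\gamma_\ell}$.
\end{lemma}

\section{Properties of the Repair Sets}\label{sec:rs}

Repair sets may be short or may overlap, as analyzed for linear codes in \cite{CFMST,CMST}. Over a fixed alphabet, each such irregularity costs a constant factor in the size of the code. A code of small excess therefore has many repair sets that are unaffected by the others.

\begin{proposition}\label{prop:rs}
There is $\epsilon=\epsilon(q,r,\delta)>0$ with the following property. Let $\cC\subseteq\Sigma^n$ have $(r,\delta)_a$-locality and $\Delta(\cC)<\epsilon n$. Then there are a set $\Omega$ with $\cC\subseteq\Omega\subseteq\Sigma^n$ and pairwise disjoint sets $S_1,\dots,S_f\subseteq[n]$, with $f\ge n/(2N)$, such that:
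\begin{enumerate}
\item $|\Omega|\le q^{rn/N}$, and $\Omega$ is linear if $\cC$ is linear;
\item each $\cC_{S_i}$ is an MDS local code;
\item if the restriction to $S_i$ of a word of $\Omega$ is replaced by any word of $\cC_{S_i}$, the result lies in $\Omega$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
Choose repair sets $T_1,T_2,\dots$ that cover $[n]$ and for which every $U_j=T_j\setminus\bigcup_{i<j}T_i$ is nonempty. Let $\Omega$ consist of the words whose restriction to $T_j$ lies in $\cC_{T_j}$ for all $j$. Call $T_j$ \emph{regular} if $|U_j|=N$ and $|\cC_{T_j}|=q^r$, and let $b$ be the number of irregular sets.

We count the words of $\Omega$ by filling in $U_1,U_2,\dots$ in order. Once the earlier coordinates are fixed, the possible values on $U_j$ have pairwise distance at least $\delta$. With $a=|U_j|$, there are thus at most $q^{\max\{0,a-\delta+1\}}$ of them. For a regular set this is $q^{ra/N}$. If $a<N$, it is at most $q^{(ra-1)/N}$, since $ra\ge1$ and
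\[
\frac{ra}{N}-(a-\delta+1)=\frac{(\delta-1)(N-a)}{N}\ge\frac1N.
\]
If $a=N$ and $T_j$ is irregular, there are at most $q^r-1$ values. Consequently,
\[
|\cC|\le|\Omega|\le\theta^b q^{rn/N},\qquad \theta=\max\{q^{-1/N},1-q^{-r}\}<1.
\]
Put $\epsilon=\log_q(1/\theta)/(2N(N+1))$. Then $\Delta(\cC)<\epsilon n$ gives $b<n/(2N(N+1))$.

The regular sets are pairwise disjoint, and the irregular ones cover at most $Nb$ coordinates. Hence there are at least $n/N-b$ regular sets, of which at most $Nb$ meet an irregular set. Let $S_1,\dots,S_f$ be the remaining regular sets, so that $f\ge n/N-(N+1)b\ge n/(2N)$. Each is disjoint from every other $T_j$, which proves 3).
\end{IEEEproof}

\section{Bounds on the Redundancy}\label{sec:bounds}

The first bound is a sphere-packing argument inside $\Omega$, in the spirit of \cite{WZL}.

\begin{theorem}\label{thm:bound}
For fixed $q,r,\delta,d$,
\[
\Delta_q(n,d;r,\delta)\ge\left\lfloor\frac{d-1}{2\delta}\right\rfloor\log_q n-O(1).
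\]
\end{theorem}
\begin{IEEEproof}
Let $t=\lfloor(d-1)/(2\delta)\rfloor$, and let $\cC$ be an LRC of distance at least $d$. We may assume that $n$ is large and $\Delta(\cC)<\epsilon n$, so Proposition~\ref{prop:rs} applies. Every word of an MDS local code agrees with some other word in $r-1$ coordinates, and so has a neighbor at distance $\delta$.

Given a codeword and $t$ of the sets $S_i$, replace its restriction to each chosen set by such a neighbor. This produces $\binom ft$ distinct words of $\Omega$ at distance $t\delta$ from the codeword. Since $2t\delta<d$, no word is produced from two codewords. Therefore $|\cC|\binom ft\le q^{rn/N}$, and the claim follows from $f\ge n/(2N)$.
\end{IEEEproof}

For linear codes with $3\delta<d\le4\delta$, the coefficient can be increased.

\begin{theorem}\label{thm:linear}
Fix $r\ge2$, $\delta\ge2$, $d>3\delta$ and a power $q$ of a prime $\ell$. Every linear code $\cC\subseteq\F_q^n$ with $(r,\delta)_a$-locality and distance at least $d$ satisfies
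\[
\Delta(\cC)\ge\gamma_\ell^{-1}\log_q n-O(1).
\]
\end{theorem}
\begin{IEEEproof}
Again we may apply Proposition~\ref{prop:rs}. The words of $\cC_{S_i}$ that vanish on $r-2$ chosen coordinates form a two-dimensional space, supported on the other $\delta+1\ge3$ coordinates. Requiring one more coordinate to vanish gives a one-dimensional subspace whose nonzero words have weight $\delta$. Different coordinates give different subspaces, because the local distance is $\delta$. Three of these subspaces therefore contain nonzero words $a_i,b_i,c_i$ with $a_i+b_i+c_i=0$. Extended by zeros, these words lie in $\Omega$.

If $i,j,k$ are not all equal, one of the indices occurs only once. Then $a_i+b_j+c_k$ is nonzero and has weight at most $3\delta$, so it is not in $\cC$. Lemma~\ref{lem:tri}, applied in $G=\Omega/\cC$, gives
\[
\frac n{2N}\le3|\Omega/\cC|^{\gamma_\ell}\le3q^{\gamma_\ell\Delta(\cC)},
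\]
as required.
\end{IEEEproof}

\section{Locator Sets without Short Relations}\label{sec:loc}

Throughout this section $h,K\ge1$ are fixed integers and $s=h+2$. We consider the equations
\begin{equation}\label{eq:mom}
\sum_i c_ix_i^j=0,\qquad 0\le j\le h,
\end{equation}
where the $c_i$ are integers, the $x_i$ are distinct elements of a field, and $0^0=1$. They say that $\sum_ic_iP(x_i)=0$ for every polynomial $P$ of degree at most $h$. Hence they are preserved when an invertible affine map is applied to all the $x_i$.

\begin{definition}
Let $p$ be a prime. A set $B\subseteq\F_p$ is \emph{$(h,K)$-free} if, whenever at most $h+2$ distinct elements $x_i\in B$ and integers $|c_i|\le K$ satisfy \eqref{eq:mom}, all the $c_i$ are zero.
\end{definition}

For $p>K$, the Vandermonde determinant rules out relations with at most $h+1$ terms. Our aim is to rule out those with $h+2$ terms while keeping $p^{1-o(1)}$ elements. We first normalize them.

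\begin{definition}
A \emph{shape} over a field $F$ is a vector $\lambda\in F^s$ with distinct entries, $\lambda_1=0$ and $\lambda_2=1$, whose entries satisfy \eqref{eq:mom} for some integers $c_i$ with $0<|c_i|\le K$. A \emph{copy} of $\lambda$ is a set $\{x+\lambda_iy:i\in[s]\}$ with $x,y\in F$ and $y\ne0$.
\end{definition}

For fixed $c_1,\dots,c_s$, the equations with $1\le j\le h$ form a system of $h$ equations in the $h$ unknowns $\lambda_3,\dots,\lambda_s$. Its Jacobian determinant is
\begin{equation}\label{eq:jac}
\det\left(jc_i\lambda_i^{j-1}\right)_{1\le j\le h,\ 3\le i\le s}=h!\prod_{i=3}^sc_i\prod_{3\le i<l\le s}(\lambda_l-\lambda_i).
\end{equation}

\begin{lemma}\label{lem:finite}
There are finitely many shapes over $\CC$, and their entries are algebraic numbers.
\end{lemma}
\begin{IEEEproof}
There are finitely many choices of the $c_i$. For each choice, \eqref{eq:jac} is nonzero at every corresponding shape, so the shape is an isolated solution of the system. A complex algebraic set has only finitely many isolated points. Moreover, field automorphisms of $\CC$ permute the shapes. Each entry thus has a finite orbit and is algebraic.
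\end{IEEEproof}

The next lemma is the reason that spheres can exclude every shape.

\begin{lemma}\label{lem:circle}
If $\lambda$ is a shape over $\CC$, there is no $z_0\in\CC$ with $|\lambda_1-z_0|=\dots=|\lambda_s-z_0|$.
\end{lemma}
\begin{IEEEproof}
Suppose that the common value is $\rho$. It is positive because the entries are distinct. The numbers $z_i=(\lambda_i-z_0)/\rho$ are distinct, have modulus one, and satisfy \eqref{eq:mom}. The $c_i$ are real, so conjugating the equation with $j=1$ yields $\sum_ic_iz_i^{-1}=0$. Hence $\sum_ic_iz_i^j=0$ for the $s$ consecutive exponents $j=-1,0,\dots,h$. The Vandermonde determinant now forces every $c_i$ to vanish, a contradiction.
\end{IEEEproof}

For a complex shape, write $\Z[\lambda]$ for the subring of $\CC$ generated by its entries.

\begin{lemma}\label{lem:lift}
Let $p>sK$ be a prime. Every shape over $\F_p$ equals $\pi(\lambda)$ for some shape $\lambda$ over $\CC$ and some ring homomorphism $\pi:\Z[\lambda]\to\F_p$. The number of shapes over $\F_p$ is bounded independently of $p$.
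\end{lemma}
\begin{IEEEproof}
Take a shape over $\F_p$ with coefficients $c_i$. Since $p$ divides $\sum_ic_i$ and $|\sum_ic_i|<p$, this sum is zero in $\Z$. The determinant \eqref{eq:jac} is nonzero modulo $p$. By the multivariate Hensel lemma, the shape lifts to a solution $\tilde\lambda$ of \eqref{eq:mom} in the $p$-adic integers, with $\tilde\lambda_1=0$ and $\tilde\lambda_2=1$. Its entries are distinct, since their residues are.

The field $\mathbb Q(\tilde\lambda)$ is finitely generated over $\mathbb Q$, so it embeds in $\CC$. The image $\lambda$ of $\tilde\lambda$ is a complex shape. Let $\pi$ be the isomorphism $\Z[\lambda]\to\Z[\tilde\lambda]$ followed by reduction modulo $p$. This proves the first claim.

By Lemma~\ref{lem:finite}, one fixed primitive polynomial in $\Z[X]$ vanishes at all entries of all complex shapes. Its reduction modulo $p$ is nonzero and vanishes at all entries of all shapes over $\F_p$. This proves the second claim.
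\end{IEEEproof}

The following proposition excludes a single shape. Its proof, which combines Lemma~\ref{lem:circle} with Behrend's construction, is given in the appendix.

\begin{proposition}\label{prop:behrend}
Let $\lambda$ be a shape over $\CC$. For every sufficiently large prime $p$ and every ring homomorphism $\pi:\Z[\lambda]\to\F_p$, there is a subset of $\F_p$ of size at least $p\exp(-O(\sqrt{\log p}))$ that contains no copy of $\pi(\lambda)$. The implied constant depends only on $\lambda$.
\end{proposition}

\begin{theorem}\label{thm:free}
There is a constant $C=C(h,K)$ such that, for every sufficiently large prime $p$, the field $\F_p$ has an $(h,K)$-free subset of size at least $p\exp(-C\sqrt{\log p})$.
\end{theorem}
\begin{IEEEproof}
By Lemmas~\ref{lem:finite} and~\ref{lem:lift}, Proposition~\ref{prop:behrend} supplies one set for each of the boundedly many shapes over $\F_p$, with a uniform implied constant. A translate of such a set still contains no copy of its shape. For any $X,Y\subseteq\F_p$, the average of $|X\cap(Y+z)|$ over $z\in\F_p$ is $|X||Y|/p$. Starting from $\F_p$ and intersecting with suitable translates in turn, we obtain a set $B$ of the stated size that contains no copy of any shape.

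Suppose that $B$ is not $(h,K)$-free, and discard the zero coefficients from a violating relation. By the Vandermonde determinant, exactly $s$ terms remain. Then $\lambda_i=(x_i-x_1)/(x_2-x_1)$ defines a shape, and $\{x_1,\dots,x_s\}\subseteq B$ is a copy of it. This is a contradiction.
\end{IEEEproof}

\section{Codes Achieving the Bounds}\label{sec:con}

We begin with codes without locality. The alphabet size is denoted by $Q$, since we will later take $Q=q^r$.

\begin{construction}\label{con:A}
Let $Q\ge2$, $D\ge4$ and $h=D-3$. Let $\beta_1,\dots,\beta_n$ be distinct elements of an $(h,Q-1)$-free subset of $\F_p$. The \emph{syndrome} of a word $y\in\{0,1,\dots,Q-1\}^n$ is
\[
\sigma(y)=\left(\sum_{i=1}^ny_i \bmod (h+2)Q,\ \ \sum_{i=1}^ny_i\beta_i,\ \dots,\ \sum_{i=1}^ny_i\beta_i^h\right),
\]
where the last $h$ sums are taken in $\F_p$. The code is a largest set of words with a common syndrome.
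\end{construction}

\begin{theorem}\label{thm:codes}
Fix integers $Q\ge2$ and $D\ge4$. For all large $n$, there is a $Q$-ary code of length $n$, distance at least $D$, and redundancy at most
\[
(D-3)\log_Qn+O(\sqrt{\log n}).
\]
In particular, the largest $Q$-ary code of length $n$ and distance at least $5$ has size $Q^n/n^{2+o(1)}$.
\end{theorem}
\begin{IEEEproof}
Let $C=C(h,Q-1)$, and choose a prime $p$ between $n\exp(2C\sqrt{\log n})$ and twice this number. For large $n$ we have $\log p\le4\log n$, so Theorem~\ref{thm:free} provides the $n$ locators. There are at most $(h+2)Qp^h$ syndromes. The redundancy of Construction~\ref{con:A} is therefore at most $h\log_Qp+O(1)$, which is of the stated form.

Suppose that two codewords $y,y'$ differ in at most $D-1=h+2$ positions, and put $c_i=y_i-y'_i$. The integer $\sum_ic_i$ is divisible by $(h+2)Q$ and has absolute value at most $(h+2)(Q-1)$, so it is zero. The other components of the syndrome give $\sum_ic_i\beta_i^j=0$ for $1\le j\le h$. Since the locator set is $(h,Q-1)$-free, we get $y=y'$.

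For $D=5$, the Hamming bound limits the size of any code to $Q^n/\binom n2$, which gives the last assertion.
\end{IEEEproof}

\begin{remark}
For $D=4$ all shapes are rational, and Behrend's original sets suffice. Irrational shapes, both real and nonreal, first occur for $D=5$.
\end{remark}

\begin{remark}
The same redundancy is achieved by a systematic code that can be constructed and encoded in deterministic polynomial time. The complex shapes do not depend on $n$. The homomorphisms, the sets in the appendix and the translates can all be found by exhaustive search in time polynomial in $p$. To encode $y$, append $\sigma(y)$ written as a $Q$-ary string $y'$. Then append $D$ copies of the syndrome of $y'$, computed by the same construction at the length of $y'$. These copies take $O(\log\log n)$ symbols. Of the three parts of the encoding, the last one in which two codewords differ contains at least $D$ differences.
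\end{remark}

Concatenation turns these codes into LRCs.

\begin{construction}\label{con:B}
Write $n=wN+m$ with $0\le m<N$, and let $D=\max\{4,\lceil d/\delta\rceil\}$. Take the code of Theorem~\ref{thm:codes} with length $w$, distance at least $D$ and alphabet size $Q=q^r$. Replace each symbol by a word of an MDS local code, using a fixed bijection. Finally, append $m$ copies of the first coordinate.
\end{construction}

\begin{theorem}\label{thm:main}
Fix $q,r,\delta$ for which an MDS local code exists. If $2\delta<d\le5\delta$, then
\[
\Delta_q(n,d;r,\delta)=\left\lfloor\frac{d-1}{2\delta}\right\rfloor\log_qn+O(\sqrt{\log n}).
\]
For fixed $d>5\delta$, we have $\Delta_q(n,d;r,\delta)\le(\lceil d/\delta\rceil-3)\log_qn+O(\sqrt{\log n})$.
\end{theorem}
\begin{IEEEproof}
Each of the $w$ blocks in Construction~\ref{con:B} is a repair set. An appended coordinate lies in the repair set obtained by substituting it for the first coordinate of the first block. Distinct codewords differ in at least $D$ blocks, and hence in at least $D\delta\ge d$ coordinates. By Theorem~\ref{thm:codes}, the size of the code is at least
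\[
q^{rw}\,w^{-(D-3)}\exp(-O(\sqrt{\log w})).
\]
Its excess is thus at most $(D-3)\log_qn+O(\sqrt{\log n})$. For $2\delta<d\le4\delta$, both $D-3$ and $\lfloor(d-1)/(2\delta)\rfloor$ equal $1$. For $4\delta<d\le5\delta$, both equal $2$. Theorem~\ref{thm:bound} completes the proof.
\end{IEEEproof}

Comparison with Theorem~\ref{thm:linear} shows that nonlinearity cannot be avoided in general.

\begin{corollary}
Let $q$ be a power of a prime $\ell$, let $r\ge2$ and $3\delta<d\le4\delta$, and suppose that an MDS local code exists. Among $q$-ary codes of length $n$ with $(r,\delta)_a$-locality and distance at least $d$, the largest code exceeds the largest linear code in size by a factor of at least $n^{1/\gamma_\ell-1-o(1)}$. For binary codes with $\delta=2$ and $d\in\{7,8\}$, this factor is greater than $n^{0.088}$ for large $n$.
\end{corollary}

Theorem~\ref{thm:free} also applies to linear codes that meet \eqref{eq:singleton} over large fields. Xing and Yuan \cite{XY} showed how to obtain such codes from hypergraphs without short cycles. For $d=9,10$, the length $q^{3/2-o(1)}$ stated there requires $(r+1)$-uniform hypergraphs of girth five with $q$ points and $q^{3/2-o(1)}$ edges. Their existence was asserted in \cite{TV}. It was later observed in \cite{HTT} that the assertion had not been proved, and a proof was given for edges of size at most six. We obtain these hypergraphs for every edge size, using the standard passage from Sidon-type sets to hypergraphs \cite{LV}.

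\begin{construction}\label{con:C}
Let $d\in\{9,10\}$, $r\ge d-1$ and $N=r+1$. Let $B\subseteq\F_p$ be $(2,2^{N+2})$-free. On the point set $X=[N]\times\F_p^2$, define the blocks
\[
E(z,x)=\left\{\left(i,\ z+2^i(x,x^2)\right):i\in[N]\right\},\qquad z\in\F_p^2,\ x\in B.
\]
For a prime power $q\ge Np^2$, fix an injection $\alpha:X\to\F_q$. The code has a coordinate $y_{E,P}\in\F_q$ for each block $E$ and each point $P\in E$. Its parity checks are
\[
\sum_{P\in E}y_{E,P}=0\quad\text{for every }E,\qquad\quad\sum_{E}\sum_{P\in E}y_{E,P}\,\alpha(P)^j=0\quad\text{for }1\le j\le d-2.
\]
\end{construction}

\begin{theorem}
Fix $d\in\{9,10\}$ and $r\ge d-1$. Over every sufficiently large field $\F_q$, there is a linear code with $(r,2)_a$-locality, distance $d$ and length at least $q^{3/2}\exp(-O(\sqrt{\log q}))$ that meets \eqref{eq:singleton}.
\end{theorem}
\begin{IEEEproof}
Choose a prime $p$ between $\frac12\sqrt{q/N}$ and $\sqrt{q/N}$, and take $B$ from Theorem~\ref{thm:free}. Construction~\ref{con:C} has $w=p^2|B|$ blocks and length $wN$, which is as large as claimed.

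We first show that the incidence graph of blocks and points has no cycle of length $2l\le8$. Suppose that such a cycle passes through blocks $E_j=E(z_j,x_j)$ and points $P_j\in E_j\cap E_{j+1}$, with indices modulo $l$. Let $i_j$ be the first component of $P_j$. Distinct points of a block have distinct first components, so $c_j=2^{i_j}-2^{i_{j-1}}\ne0$. Distinct blocks with the same $x$ are disjoint, so $x_j\ne x_{j+1}$. Summing around the cycle gives
\[
\sum_{j=1}^lc_j(1,x_j,x_j^2)=0.
\]
Collect the terms with equal $x_j$. Every resulting coefficient vanishes, by the choice of $B$, so each value among the $x_j$ occurs at least twice. This forces $l=4$, $x_1=x_3$, $x_2=x_4$ and $c_1+c_3=0$. The last equation reads $2^{i_1}+2^{i_3}=2^{i_2}+2^{i_4}$. It implies $i_1\in\{i_2,i_4\}$, a contradiction.

Now suppose that a nonzero codeword has weight at most $d-1$. The global checks also hold for $j=0$, as the sum of the local checks. By the Vandermonde determinant, $\sum_{E\ni P}y_{E,P}=0$ for every point $P$. The support of the codeword is thus a nonempty set of at most nine edges of the incidence graph, with no vertex of degree one. It contains a cycle of length at most eight, which is impossible.

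The code therefore has distance at least $d$, and its dimension is at least $k=wr-(d-2)$. Take a subcode of dimension $k$. Since $d-2<r$, we have $\lceil k/r\rceil=w$, and the right-hand side of \eqref{eq:singleton} equals $d$.
\end{IEEEproof}

\section{Conclusion}\label{sec:end}

We found the coefficient of $\log_qn$ in the optimal redundancy of double-error-correcting codes over every alphabet. We did the same for LRCs with $2\delta<d\le5\delta$ over every alphabet that admits an MDS local code. Three questions are left open.
\begin{itemize}
\item For $d>5\delta$, our bounds place the coefficient between $\lfloor(d-1)/(2\delta)\rfloor$ and $\lceil d/\delta\rceil-3$, and they do not meet. Without locality, the first open distance is now $6$.
\item We do not know whether linear codes of distance $5$ can reach the coefficient $2$ when $q\ge5$.
\item The true order of the error term in Theorem~\ref{thm:main} is undetermined for $d>3\delta$.
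\end{itemize}

\appendix[Proof of Proposition~\ref{prop:behrend}]

Choose an integer $a\ge1$ such that every $\mu_i=a\lambda_i$ is an algebraic integer. The ring $R=\Z[\mu_1,\dots,\mu_s]\subseteq\Z[\lambda]$ has a finite $\Z$-basis $\omega_1,\dots,\omega_g$. For $z\in R$, let $\|z\|$ be the largest absolute value of its coordinates in this basis. There is an integer $\Gamma\ge1$, independent of $p$ and $\pi$, such that
\begin{align}
\|az-az'-\mu_i(z''-z')\|&\le\Gamma\max\{\|z\|,\|z'\|,\|z''\|\}&&\text{for all }z,z',z''\in R,\ i\in[s],\label{eq:lin}\\
[R:zR]&\le(\Gamma\|z\|)^g&&\text{for all }z\in R\setminus\{0\}.\label{eq:index}
\end{align}
The first inequality holds by linearity. For the second, the index is the absolute value of the determinant of multiplication by $z$, and this determinant is a form of degree $g$ in the coordinates of $z$.

The kernel of $\pi$ on $R$ is an ideal of index $p$. Hence \eqref{eq:index} gives
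\begin{equation}\label{eq:short}
\|z\|\ge p^{1/g}/\Gamma\qquad\text{whenever }z\in R\setminus\{0\}\text{ and }\pi(z)=0.
\end{equation}
Set
\[
\nu=\left\lceil\sqrt{\log p}\right\rceil,\qquad M=\left\lfloor(p^{1/g}/\Gamma)^{1/\nu}\right\rfloor,\qquad H=\lfloor M/\Gamma\rfloor.
\]
For $\xi=(\xi_0,\dots,\xi_{\nu-1})\in R^\nu$, define $\varphi(\xi)=\pi\big(\sum_j\xi_jM^j\big)$. This map is additive, and $\varphi(z\xi)=\pi(z)\varphi(\xi)$ for $z\in R$.

\textbf{Claim 1)}: If $\|\xi_j\|\le M-1$ for all $j$ and $\varphi(\xi)=0$, then $\xi=0$.

Indeed, $\|\sum_j\xi_jM^j\|\le M^\nu-1<p^{1/g}/\Gamma$, so the sum is zero by \eqref{eq:short}. The first nonzero $\xi_j$, if there were one, would then have all its coordinates divisible by $M$. This is impossible.

Let $W\subseteq R$ be the set of elements whose coordinates lie in $\{0,\dots,H-1\}$. By Claim 1), $\varphi$ is injective on $W^\nu$. We regard $W^\nu$ as a subset of $\CC^\nu$, with the Hermitian norm $|\cdot|$.

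\textbf{Claim 2)}: Some set $Y\subseteq W^\nu$ of size at least $p\exp(-O(\sqrt{\log p}))$ consists of vectors of equal norm.

Write $\xi_j=\sum_u\xi_{j,u}\omega_u$. Then
\[
|\xi|^2=\sum_{u,v\in[g]}\Big(\sum_j\xi_{j,u}\xi_{j,v}\Big)\omega_u\overline{\omega_v}.
\]
Each of the $g^2$ inner sums is an integer in $[0,\nu H^2)$. Let $Y$ be a largest subset of $W^\nu$ on which all of them are constant. For large $p$,
\[
\frac{p^{1/(g\nu)}}{4\Gamma^2}\le H\le\exp(\sqrt{\log p}),
\]
and therefore
\[
|Y|\ge\frac{H^{g\nu}}{(\nu H^2)^{g^2}}\ge\frac{p}{(4\Gamma^2)^{g\nu}(\nu H^2)^{g^2}}\ge p\exp(-O(\sqrt{\log p})).
\]

\textbf{Claim 3)}: The set $\varphi(Y)$ contains no copy of $\pi(\lambda)$.

Suppose that $\xi^{(1)},\dots,\xi^{(s)}\in Y$ satisfy $\varphi(\xi^{(i)})=x+\pi(\lambda_i)y$ with $y\ne0$. Put $\eta=\xi^{(2)}-\xi^{(1)}$. Since $\lambda_1=0$ and $\lambda_2=1$, we have $\varphi(\xi^{(1)})=x$ and $\varphi(\eta)=y$. In particular, $\eta\ne0$. For each $i$,
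\[
\varphi\big(a\xi^{(i)}-a\xi^{(1)}-\mu_i\eta\big)=a\pi(\lambda_i)y-\pi(\mu_i)y=0.
\]
By \eqref{eq:lin}, each component $z$ of the argument has $\|z\|\le\Gamma(H-1)\le M-1$. Claim 1) now gives $\xi^{(i)}=\xi^{(1)}+\lambda_i\eta$ in $\CC^\nu$. Write $\xi^{(1)}=\zeta-z_0\eta$, where $z_0\in\CC$ and $\zeta$ is orthogonal to $\eta$. Then
\[
|\xi^{(i)}|^2=|\zeta|^2+|\lambda_i-z_0|^2|\eta|^2.
\]
The left-hand side does not depend on $i$, so neither does $|\lambda_i-z_0|$. This contradicts Lemma~\ref{lem:circle}.

Since $|\varphi(Y)|=|Y|$, the set $\varphi(Y)$ has the required properties. \hfill$\blacksquare$

\end{document}
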